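\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newc|ommand{\cZ}{\mathcal{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}

\begin{document}

\title[$\cZ$-compactifiability is not a simple homotopy invariant]
{$\cZ$-compactifiability of open manifolds is not a simple homotopy invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $4k+2\geq10$ we construct two contractible open manifolds of the same infinite simple homotopy type, one of which admits a $\cZ$-compactification while the other does not. Their products with the Hilbert cube are homeomorphic. Consequently, no conditions on the fundamental group at infinity, the shape of the end, or its $K$-theoretic invariants can characterize the $\cZ$-compactifiable open manifolds. The obstruction is surgery-theoretic: a $\cZ$-boundary forces a uniform bound on certain Arf invariants over a valued field of characteristic two.
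\end{abstract}

\maketitle

\section{Introduction}

A \emph{$\cZ$-compactification} of a space $X$ is a compact metric ANR $\widehat X=X\sqcup Z$ in which $Z$ is a \emph{$\cZ$-set}. This means that $Z$ is closed and that some homotopy $\alpha_\varepsilon$ of $\widehat X$ satisfies $\alpha_0=\operatorname{Id}$ and $\alpha_\varepsilon(\widehat X)\subset X$ for all $\varepsilon>0$. In particular, $X\hookrightarrow\widehat X$ is a homotopy equivalence.

The classical compactification theorems are stated in terms of homotopy theory and $K$-theory at infinity. Siebenmann \cite{Sie65} decides in these terms whether an open manifold of dimension at least six is the interior of a compact manifold. Chapman and Siebenmann \cite{CS76} prove that a Hilbert cube manifold is $\cZ$-compactifiable exactly when it is inward tame and two obstructions $\sigma_\infty$ and $\tau_\infty$ vanish. In both cases the answer depends only on the infinite simple homotopy type \cite{Sie70}.

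For polyhedra there is no such theorem, by an example of Guilbault \cite{Gui01}, although there is one after multiplication by a finite-dimensional cube \cite{Fer00}. Finite-dimensional manifolds appeared to be better behaved. Gu and Guilbault \cite{GG20} show that, in high dimensions, the Chapman--Siebenmann conditions on $M$ already make $M\times[0,1]$ $\cZ$-compactifiable. Gu \cite{Gu26} shows that the signature obstruction which prevents the Kwasik--Schultz $4$-manifolds from being collared does not prevent them from having a $\cZ$-boundary. The problem of characterizing $\cZ$-compactifiable manifolds is discussed in \cite[Sec.~5]{GT03}, \cite[Sec.~8]{Gui16} and \cite{GG20}. We show that it has no solution of the classical kind. Write $I^\infty$ for the Hilbert cube.

\begin{theorem}\label{Th: main}
Let $n\geq10$ and $n\equiv2\pmod 4$. There are contractible smooth open $n$-manifolds $M$ and $M'$ with the following properties.
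\begin{enumerate}[(a)]
\item There is an infinite simple homotopy equivalence $M'\to M$. In particular, $M'\times I^\infty\cong M\times I^\infty$.
\item $M$ admits a $\cZ$-compactification.
\item $M'$ admits no $\cZ$-compactification.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{Cor: no characterization}
In these dimensions, no property which depends only on the infinite simple homotopy type and the tangent bundle is equivalent to $\cZ$-compactifiability, even among contractible open manifolds.
\end{corollary}

Thus the Chapman--Siebenmann conditions cannot be completed to a characterization by adding conditions on the pro-homotopy groups at infinity, on the shape of the end, or on the product with $I^\infty$. Every necessary condition of this kind is satisfied by $M'$.

We fix some terminology. Let
\[
 D=\langle a,b\mid a^2=b^2=1\rangle,\qquad \tau=ab,
\]
and let $D$ act on $\mathbb R$ so that $a$ changes signs and $\tau$ adds one. For a discrete group $\pi$, a \emph{$\pi$-marking} of a space $X$ is a principal $\pi$-bundle over $X$; we usually specify it by a homomorphism $\pi_1X\to\pi$. Given a $D$-marking $\overline X\to X$, we put $X^+=\overline X/\langle\tau\rangle$ and write $T$ for the covering involution of $X^+$. A \emph{height} is a $D$-equivariant map $h:\overline X\to\mathbb R$. Heights exist, and extend from closed subsets, by partitions of unity.

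Throughout, $n=2m$ with $m\geq5$. A space is \emph{sparse} if it is homotopy equivalent to a finite complex with no cells of dimensions $3,\dots,n-4$.

Let $q$ be a quadratic form over a field $K$ of characteristic two whose polar form $\lambda$ is nondegenerate. Split the form into mutually orthogonal planes with bases $\xi_i,\eta_i$. The \emph{Arf invariant} of $q$ is the class
\begin{equation}\label{Eq: Arf}
 \sum_i\frac{q(\xi_i)q(\eta_i)}{\lambda(\xi_i,\eta_i)^2}
 \in K/\{c^2+c:c\in K\},
\end{equation}
which is independent of the choices.

The proof runs as follows. The manifold $M$ comes from a high-dimensional version of Gu's relative cap \cite{Gu26}, and its $\cZ$-boundary is a homology sphere with a continuum of Case--Chamberlin type \cite{CC60} collapsed to a point. We obtain $M'$ by changing the $j$th cross-section of the end by a surgery obstruction $\theta_j$. This element dies in the fundamental group of the previous cross-section, which is why the changes fit together. It is built from Cappell's forms \cite{Cap74}, using two involutions whose distance apart is a parameter $\ell_j$ that we are free to choose.

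A finite cover of the end has a $D$-marking. A $\cZ$-compactification supplies a chain contraction in the middle degrees which changes heights by a bounded amount. Although this contraction has only mod $2$ coefficients, it can be lifted to local systems that are unipotent modulo a maximal ideal. Such a local system detects $\theta_j$, and the lifted contraction bounds $\ell_j$ by a fixed multiple of its rank. We choose $\ell_j$ to grow faster.

Several ingredients are classical. The quadratic form we use is a twisted version of the one of Browder and Livesay \cite{BL73}. Arf invariants with polynomial values are the standard way to detect Cappell's forms; see \cite{CD04}. Passing from mod $p$ acyclicity to covers of $p$-power order is familiar from knot concordance \cite{CG86}. The failure of proper homotopy rigidity for contractible manifolds is studied in \cite{Kim26}.

Section~2 constructs the two manifolds. Section~3, which is independent of that construction, proves the bound on Arf invariants. Section~4 computes the invariants and proves the theorem.

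\section{The two manifolds}

In this section $m$ is odd.

\subsection{The groups}

Let $F$ be the free group on $x,y$, and put $G=F*D$. The group that drives the construction is $G$. The following lemma places it under a finite cover of a homology sphere, and is needed only to make the examples contractible.

\begin{lemma}\label{Lemma: group}
There are a finite acyclic $2$-complex with fundamental group $\Gamma$ and a homomorphism $\Psi:\Gamma\to G^{A_5}\rtimes A_5$, whose projection to $A_5$ is onto, with the following properties. Let $\Gamma^0$ be the kernel of $\Gamma\to A_5$, and let $\psi_c:\Gamma^0\to G$, $c\in A_5$, be the coordinates of $\Psi$. Then $\Gamma^0$ contains a copy of $F$ and two involutions $\ba,\bb$ such that
\begin{enumerate}[(a)]
\item $\psi_1$ is the identity on $F$, and each $\psi_c(F)$ lies in a conjugate of $F$;
\item $\psi_c(\ba)=a$ for all $c$, while $\psi_1(\ba\bb)=\tau^3$ and $\psi_c(\ba\bb)=\tau$ for $c\ne1$.
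\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Pi$ be the binary icosahedral group. It is perfect and has a presentation with two generators and two relations, whose $2$-complex is therefore acyclic. Let $\Gamma=\Pi_1*\Pi_2*\Pi_3*\Pi_4$ be the free product of four copies of $\Pi$.

The group $\Pi$ is a central extension of $A_5$ by a group of order two. For an involution $p\in G$, let
$\iota_p:\Pi\to\langle p\rangle^{A_5}\rtimes A_5$
be the standard embedding of this extension in the wreath product. It takes the central involution to the constant function $p$. For $\delta\in G$, let $\underline\delta\in G^{A_5}$ have value $\delta$ at $1$ and be trivial elsewhere. Define $\Psi$ on the four factors by
\[
 \iota_a,\qquad
 \underline\tau^{-1}\iota_b\,\underline\tau,\qquad
 \underline x^{-1}\iota_a\,\underline x,\qquad
 \underline y^{-1}\iota_a\,\underline y .
\]
Let $\ba$ and $\bb$ be the central involutions of $\Pi_1$ and $\Pi_2$. Since $a\tau^{-1}b\tau=\tau^3$, assertion (b) holds.

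Choose a noncentral $g\in\Pi$, with copies $g_i\in\Pi_i$. Then
\[
 \Psi(g_1g_3^{-1})
 =\bigl(\iota_a(g)\,\underline x^{-1}\iota_a(g)^{-1}\bigr)\,\underline x .
\]
This function has value $x$ at $1$, has value $x^{-1}$ or $ax^{-1}a$ at one other coordinate, and is trivial elsewhere. The same holds for $g_1g_4^{-1}$ with $y$ in place of $x$, with the same coordinate and the same alternative. These two elements therefore generate a copy of $F$ satisfying (a).
\end{proof}

We record a consequence of the multiplication rule in a wreath product.
\begin{equation}\label{Eq: conjugates}
\begin{minipage}{0.82\textwidth}
As $\gamma$ runs over a transversal of $\Gamma^0$, the homomorphisms $g\mapsto\psi_1(\gamma g\gamma^{-1})$ run once through the $\psi_c$, up to conjugation in $G$.
\end{minipage}
\end{equation}

Put $F_0=F$ and $Q_0=1$. Suppose that a rank-two subgroup $F_{j-1}\leq F$ has been chosen. Pick $1\ne k_j\in F_{j-1}$. Since $F$ is residually a finite $2$-group, there is a finite $2$-group quotient $F\to Q_j$ in which $k_j$ is nontrivial. Let $F_j$ be a rank-two subgroup of the $i$th derived subgroup of $F_{j-1}$, where $i\geq1$ is the derived length of $Q_j$. Finally, choose odd positive integers $\ell_1,\ell_2,\dots$ with
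\begin{equation}\label{Eq: lengths}
 \ell_{j+1}\geq3\ell_j,\qquad \ell_j\geq j\,|Q_j| .
\end{equation}

Put $\Gamma_j=\Gamma/\langle\!\langle F_j\rangle\!\rangle$, and let $\Gamma_j^0$ be the image of $\Gamma^0$ in $\Gamma_j$. It has index $60$. By Lemma \ref{Lemma: group}(a), every $\psi_c(F_j)$ dies in $Q_j*D$. Hence, by \eqref{Eq: conjugates}, $\psi_1$ induces homomorphisms
\begin{equation}\label{Eq: markings}
 \Gamma_j^0\longrightarrow Q_j*D\qquad(j\geq0).
\end{equation}
Their projections to $D$ all factor through $\Gamma^0_0\to D$.

\subsection{The $\cZ$-compactifiable manifold}

Embed the acyclic $2$-complex in $S^{n-1}$, and let $A_-$ be a smooth regular neighborhood. Let $A$ be the closure of the complement of $A_-\times[-1,1]$ in $S^n$, and put $Y=\partial A$. By general position and Alexander duality, $A$ is contractible. The manifold $Y$ is the double of $A_-$, which has only handles of index at most two. Thus $Y$ is sparse and $\pi_1Y=\Gamma$.

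Represent $x,y$ by an embedded wedge of two circles in $Y$. Span the circles by disks in $A$ which meet only at the base point, and let $\Delta_0$ be the union of the disks. Let $B_0$ be a regular neighborhood of $\Delta_0$, meeting $Y$ in a regular neighborhood $H_0$ of the circles. Then $B_0$ is a ball and $\pi_1H_0=F_0$. Inductively, represent a basis of $F_j$ by a wedge of two circles in $\Int H_{j-1}$, span it by a wedge of disks $\Delta_j\subset\Int_AB_{j-1}$, and choose a regular neighborhood $B_j\subset\Int_AB_{j-1}$. Put $H_j=B_j\cap Y$, and set
\[
 \Phi=\bigcap_jB_j,\qquad M=A-(\Phi\cup Y).
\]

Let $\mathcal P_j$ be the union of $B_j$ and a collar of $Y$, with corners rounded. Choose the collars so that the $\mathcal P_j$ are strictly nested and intersect in $\Phi\cup Y$. Write
\[
 Y_j=\operatorname{Fr}_A\mathcal P_j,\qquad
 W_j=\mathcal P_j-\Int_A\mathcal P_{j+1},\qquad
 N_j=\mathcal P_j\cap M,\qquad
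 A_0=A-\Int_A\mathcal P_0 .
\]
Then $M=A_0\cup W_0\cup W_1\cup\cdots$ and $N_j=W_j\cup W_{j+1}\cup\cdots$.

\begin{proposition}\label{Prop: model}
\begin{enumerate}[(a)]
\item $M$ is contractible, and $A/\Phi$ is a $\cZ$-compactification of $M$.
\item The spaces $Y_j$, $W_j$ and $N_j$ have fundamental group $\Gamma_j$.
\item The spaces $N_j$ and the double of $N_0$ are sparse, and $H_k(Y_j)=0$ for $3\leq k\leq n-4$ with all local coefficients.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $O\subset A$ be a connected open neighborhood of $\Phi$. We claim that
\begin{equation}\label{Eq: deletion}
 O-(\Phi\cup Y)\longrightarrow O
\end{equation}
is a homotopy equivalence. Deleting $Y$ has no effect on homotopy type. The set $O-\Phi$ is the increasing union of the sets $O-B_i\simeq O-\Delta_i$, for large $i$, and $\Delta_i$ has codimension at least three. Hence \eqref{Eq: deletion} is an isomorphism on $\pi_0$ and $\pi_1$. The universal cover of $O$ is trivial over a ball $B_i\subset O$, so its homology relative to the complement of the preimage of $\Phi$ is a direct sum of copies of
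\[
 H_k(O,O-\Phi)\cong\varinjlim H^{n-k}(B_i,H_i)
 \cong\varinjlim\widetilde H^{n-k-1}(H_i).
\]
This limit is zero because $F_{i+1}\leq[F_i,F_i]$. Whitehead's theorem proves the claim. In particular, $M\simeq A$ and $N_j\simeq\mathcal P_j$.

We use the following special case of \cite[Prop.~2.1]{BM91}. Let $Z$ be closed and nowhere dense in a finite-dimensional compact metric space whose complement is an ANR. If every point of $Z$ has arbitrarily small neighborhoods $O$ with $O-Z$ contractible, then the space is an ANR and $Z$ is a $\cZ$-set. The space $A/\Phi$ is the one-point compactification of $A-\Phi$, so it is metrizable and finite-dimensional. At the added point we use the images of the sets $\Int_AB_i$, together with \eqref{Eq: deletion}. At the other points of the remainder we use half-balls. This proves (a).

The manifold $\mathcal P_j$ is a collar of $Y$ with two $2$-handles attached along a basis of $F_j$. Dually, it is a collar of $Y_j$ with two $(n-2)$-handles. Also $W_j$ is the complement in $\mathcal P_j$ of a regular neighborhood of $Y\cup\Delta_{j+1}$. These descriptions give (b). They also show that $\mathcal P_j$ is sparse, and that the double of $N_0$ has the homotopy type of $\mathcal P_0$ with two $(n-2)$-cells attached. The last assertion follows from the exact sequence of $(\mathcal P_j,Y_j)$.
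\end{proof}

\subsection{The second manifold}

For elements $p,p'$ of a group $\pi$ with $p^2=p'^2=1$, let $\langle p,p'\rangle$ denote the skew-hermitian form on the free $\mathbb Z\pi$-module with basis $\mathbf e,\mathbf f$ given by
\[
 \lambda(\mathbf e,\mathbf e)=\lambda(\mathbf f,\mathbf f)=0,\qquad
 \lambda(\mathbf e,\mathbf f)=1,\qquad
 \mu(\mathbf e)=p,\qquad \mu(\mathbf f)=p'.
\]
The required relation $\lambda(\mathbf e,\mathbf e)=\mu(\mathbf e)-\overline{\mu(\mathbf e)}$ holds because $p=p^{-1}$, and likewise for $\mathbf f$. The form is simple and represents an element of $L_n^s(\pi)$. Over $\mathbb Z\Gamma$, put
\begin{equation}\label{Eq: theta}
 p_j=(\ba\bb)^{\ell_j}\ba,\qquad
 \theta_j=\langle\ba,p_j\rangle\oplus-\langle\ba,k_j^{-1}p_jk_j\rangle,\qquad
 \Theta_j=\theta_1\oplus\cdots\oplus\theta_j .
\end{equation}
Since $k_{j+1}\in F_j$, the form $\theta_{j+1}$ represents zero in $L^s_n(\Gamma_j)$.

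Wall's realization theorem \cite[Thm.~5.8]{Wal99} gives a smooth normal cobordism
\[
 (U_j;Y_j,Y_j')\longrightarrow Y_j\times([0,1];0,1)
\]
which is the identity on $Y_j$ and a simple homotopy equivalence on $Y_j'$. The manifold $U_j$ is a collar of $Y_j$ with $m$-handles attached along null-homotopic spheres. These handles give immersed $m$-spheres in $U_j$ whose intersections and self-intersections are those of $\Theta_j$ over $\mathbb Z\Gamma_j$. We take $U_0=Y_0\times[0,1]$.

\begin{proposition}\label{Prop: twin}
There are a smooth open manifold
$M'=A_0\cup W_0'\cup W_1'\cup\cdots$, with $\partial W_j'=Y_j'\sqcup Y_{j+1}'$, and an infinite simple homotopy equivalence $f:M'\to M$. The map $f$ is the identity on $A_0$ and restricts to homotopy equivalences from $N_j'=W_j'\cup W_{j+1}'\cup\cdots$ to $N_j$.
\end{proposition}

\begin{proof}
The union $(-U_j)\cup_{Y_j}W_j\cup_{Y_{j+1}}U_{j+1}$ has a degree-one normal map to $W_j$ which is a simple homotopy equivalence on the boundary. Its surgery obstruction in $L_n^s(\Gamma_j)$ is $\Theta_{j+1}-\Theta_j=0$. Surgery relative to the boundary \cite[Thm.~3.2]{Wal99} therefore produces a simple homotopy equivalence of triads
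\[
 (W_j';Y_j',Y_{j+1}')\longrightarrow(W_j;Y_j,Y_{j+1}).
\]
Let $f$ be the union of these maps and the identity of $A_0$. Homotopy inverses and homotopies may be chosen piece by piece, so $f$ and its restrictions $N_j'\to N_j$ are proper homotopy equivalences. Since $f$ is simple on every piece and on every common boundary, it is an infinite simple homotopy equivalence \cite{Sie70}.
\end{proof}

\section{A bound on Arf invariants}

\subsection{A proper chain contraction}

Let $X_0$ be a sparse smooth open $n$-manifold with a $D$-marking and a $\cZ$-compactification $\widehat X_0$. The marking extends over $\widehat X_0$. Choose a height $h$ for this extension. Triangulate $X_0$ so that $h$ varies by at most $1/2$ on each simplex of $\overline X_0$.

For each simplex of $X_0^+$, take the lift to $\overline X_0$ on which the minimum of $h$ lies in $[0,1)$. These lifts form a basis of
\[
 C_*=C_*(\overline X_0;\F)
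\]
over $\F[\tau^{\pm1}]$. The matrix of $\partial$ has finitely many nonzero entries in each row and column, and its entries involve only $1$ and $\tau$.

\begin{lemma}\label{Lemma: contraction}
There are an integer $R\geq1$ and homomorphisms $s:C_k\to C_{k+1}$, for $k=m-2$ and $k=m-1$, such that
\begin{enumerate}[(a)]
\item $\partial s+s\partial=1$ on $C_{m-1}$;
\item the matrix of $s$ is both row-finite and column-finite;
\item its entries involve only powers $\tau^i$ with $|i|\leq R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a matrix \emph{bounded} if it satisfies (c) for some $R$. Let $g:P\to X_0$ be a cellular homotopy equivalence from a finite complex without cells of dimensions $3,\dots,n-4$. There are a map $r:\widehat X_0\to P$ and a homotopy $H_\varepsilon$ of $\widehat X_0$ from the identity to $gr$. After replacing $H_\varepsilon$ by $\alpha_{\varepsilon(1-\varepsilon)}H_\varepsilon$, it carries $X_0$ into $X_0$. Since $\widehat X_0$ is compact, the variation of $h$ along lifted tracks of $H$ is bounded.

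Apply cellular approximation to $r|X_0$ and then to $H|X_0\times[0,1]$. Working in the $D$-covers, we keep the image of each cell in the smallest subcomplex which contained it, so the variation of $h$ remains bounded. The chain map of $gr$ vanishes in degrees $3,\dots,n-4$. The homotopy therefore gives a bounded column-finite matrix $s_1$ with
\[
 \partial s_1+s_1\partial=1\qquad\text{in degrees }3,\dots,n-4.
\]
The same argument applies to the dual cell decomposition, whose boundary matrix is the conjugate transpose of $\partial$. Transposing back gives a bounded row-finite matrix $s_2$ with
\[
 \partial s_2+s_2\partial=1\qquad\text{in degrees }4,\dots,n-3.
\]

The product $\gamma=s_2s_1$ is defined and bounded. Since $m\geq5$, in degrees $m-2$ and $m-1$ we have
\[
 \partial\gamma+\gamma\partial
 =(1+s_2\partial)s_1+s_2s_1\partial=s_1+s_2 .
\]
Enumerate the simplices and split $\gamma$ into its upper and lower triangular parts. This writes $\gamma=\gamma_1+\gamma_2$ with $\gamma_1$ column-finite and $\gamma_2$ row-finite, both bounded. Then
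\[
 s=s_1+\partial\gamma_1+\gamma_1\partial
  =s_2+\partial\gamma_2+\gamma_2\partial
\]
has all the required properties.
\end{proof}

\subsection{The coefficients and the quadratic form}

Let $K=\F(t,u)$. For a positive integer $\kappa$, give $K$ the non-archimedean absolute value determined by
\[
 \Bigl|\sum c_{ij}\,t^i(1+u)^j\Bigr|
 =\max\{e^{\,i-\kappa j}:c_{ij}\ne0\},\qquad c_{ij}\in\F .
\]
Thus $|t|=e$, $|u|=1$ and $|1+u|=e^{-\kappa}$. The value group is $e^{\mathbb Z}$, so the unit ball $\mathcal O\subset K$ is a discrete valuation ring.

Let $Q$ be a finite $2$-group of order $d$. Let $V=K[Q]$ be its regular representation, with the standard symmetric form $v\cdot w$ and the maximum norm $|v|$. Let $\beta$ be the diagonal matrix with entries $\beta_1=u$ and $\beta_g=1$ for $g\ne1$. Take two copies $V_1,V_2$ of $V$, and give $E=V_1\oplus V_2$ the alternating form
\[
 \omega\bigl((v,v'),(w,w')\bigr)=v\cdot w'+v'\cdot w .
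\]
Define an $\omega$-preserving representation $\rho$ of $Q*D$ on $E$ by
\begin{equation}\label{Eq: representation}
 g(v,v')=(gv,gv')\ \ (g\in Q),\quad
 a(v,v')=(\beta v',\beta^{-1}v),\quad
 \tau(v,v')=(tv,t^{-1}v').
\end{equation}

Let $(Q*D)^+$ be the preimage of $\langle\tau\rangle\leq D$. It is generated by $Q$, $aQa$ and $\tau$, and it preserves $V_1$ and $V_2$. An element $g$ with image $\tau^\nu$ acts on $V_1$ as $t^\nu\rho_0(g)$, where $\rho_0(g)$ is a monomial matrix whose nonzero entries are powers of $u$. Modulo $1+u$, the matrix $\rho_0(g)$ belongs to the regular representation of $Q$. On $V_2$ the element $g$ acts as $t^{-\nu}$ times a monomial matrix of the same kind. Consequently,
\begin{equation}\label{Eq: trace bound}
 |\tr\rho(g)|\leq e^{|\nu|}.
\end{equation}
Let $\mathfrak a$ be the $\F$-span of the matrices $\rho_0(g)-1$. The $d$th power of the augmentation ideal of $\F[Q]$ is zero, so
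\begin{equation}\label{Eq: nilpotence}
 \mathfrak a^d\subset(1+u)\,M_d(\F[u^{\pm1}]).
\end{equation}

Now let $X$ be a smooth $n$-manifold with a $(Q*D)$-marking $\widetilde X\to X$ and a height $h$ for the induced $D$-marking. The representation $E$ defines a local system on $X$, and $V_1$ defines a local system $L$ on $X^+$. The fiber of $E$ below $y\in X^+$ is $L_y\oplus L_{Ty}$. In particular, $H_*(X^+;L)=H_*(X;E)$.

Give the fibers of $L$ the norms
\[
 \|[\tilde y,v]\|=e^{-h(\tilde y)}|v|,\qquad \tilde y\in\widetilde X,\ v\in V_1 .
\]
These are well defined, and since $h(a\tilde y)=-h(\tilde y)$ they satisfy
\begin{equation}\label{Eq: dual norms}
 \|v\|=\max_{0\ne v'\in L_{Ty}}\frac{|\omega(v,v')|}{\|v'\|}\qquad(v\in L_y).
\end{equation}
A singular or cellular chain with coefficients in $L$ consists of a flat section over each of its cells. Its \emph{norm} is the maximum of the norms of these sections at all points. Taking boundaries and subdividing do not increase the norm.

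Let $\lambda$ be the intersection form on $H_m(X^+;L)$ which pairs $z$ with $Tz'$ by means of $\omega$. It is the usual intersection form on $H_m(X;E)$. An immersed $m$-sphere $S$ in $X$, with a chosen lift to $\widetilde X$, and a vector $v\in E$ determine a class $S\otimes v$. In terms of Wall's intersection numbers,
\begin{equation}\label{Eq: lambda on spheres}
 \lambda(S\otimes v,S'\otimes v')=\omega\bigl(v,\lambda(S,S')v'\bigr).
\end{equation}

\begin{lemma}\label{Lemma: quadratic form}
There is a quadratic form $q$ on $H_m(X^+;L)$, with polar form $\lambda$, such that
\begin{enumerate}[(a)]
\item $|q(z)|\leq\|z\|^2$ and $|\lambda(z,z')|\leq\|z\|\,\|z'\|$ for all cycles $z,z'$;
\item $q(S\otimes v)=\omega(v,\mu(S)v)$ for every immersed sphere $S$ and every $v\in V_1\cup V_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Sigma$ be a finite complex of dimension at most $m+1$, and let $\varphi:\Sigma\to X^+$ be a PL map whose projection to $X$ is in general position. Subdivide so that $\varphi(\sigma)$ misses $T\varphi(\sigma')$ whenever the simplices $\sigma$ and $\sigma'$ meet. If $\dim\sigma+\dim\sigma'=n$, and $v,v'$ are flat sections over $\sigma,\sigma'$, put
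\[
 c(v\sigma,v'\sigma')=
 \sum_{y\in\varphi(\sigma)\cap T\varphi(\sigma')}\omega(v_y,v'_{Ty}).
\]
This pairing is symmetric. Counting endpoints of arcs of intersection shows that $c(\partial w,z)=c(w,\partial z)$ for an $(m+1)$-chain $w$ and an $m$-chain $z$.

For $z=\sum v_\sigma\sigma$, define $q(z)$ to be the sum of $c(v_\sigma\sigma,v_{\sigma'}\sigma')$ over unordered pairs of distinct $m$-simplices. This is a quadratic form on chains. Its polar form is $c$, because $c$ vanishes when $\sigma=\sigma'$. If $z$ is a cycle and $w$ is supported on one $(m+1)$-simplex, then $c(z,\partial w)=0$, and $q(\partial w)=0$ by our choice of subdivision. Hence $q(z+\partial w)=q(z)$, and $q$ descends to $H_m(\Sigma;\varphi^*L)$.

The value of $q$ is unchanged by subdivision and by sufficiently small perturbations of $\varphi$. Two cycles which are homologous in $X^+$ are homologous in some common $(\Sigma,\varphi)$. Thus $q$ is well defined on $H_m(X^+;L)$.

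General position can be achieved by arbitrarily small perturbations, so (a) follows from \eqref{Eq: dual norms} and the ultrametric inequality. In (b), the class $S\otimes v$ is carried by one lift of $S$ to $X^+$. A double point of $S$ with group element $g\notin(Q*D)^+$ gives one pair $\{y,Ty\}$ on this lift, and contributes $\omega(v,gv)$. The other double points contribute nothing, and for them $\omega(v,gv)=0$.
\end{proof}

\subsection{The bound}

Return to $X_0$, $h$ and $R$ as in Lemma \ref{Lemma: contraction}. In this subsection
\[
 X=U\cup N
\]
is a smooth open $n$-manifold, $U$ is a compact codimension-zero submanifold, and the closure $N$ of its complement is identified with a neighborhood of infinity in $X_0$. We assume that $X$ has a $(Q*D)$-marking which induces on $N$ the given $D$-marking. We take
\begin{equation}\label{Eq: kappa}
 \kappa=3Rd,\qquad d=|Q|.
\end{equation}
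Extend $h$ from $N$ to $X$. Choose a triangulation of $X$ which agrees with that of $X_0$ outside a compact set, and for which $h$ still varies by at most $1/2$ on each lifted simplex.

The important feature of the next two results is that $R$ does not depend on $X$, $N$ or $Q$.

\begin{lemma}\label{Lemma: filling}
Suppose that $H_{m-1}(N^+;L)=0$. Then every simplicial $(m-1)$-cycle $z$ with coefficients in $L$, supported sufficiently near infinity, bounds a singular chain in $N^+$ of norm at most $e^{3Rd+1}\|z\|$.
\end{lemma}

\begin{proof}
We first prove this with some constant $c'$, depending on all the data, in place of $e^{3Rd+1}$. Choose a closed neighborhood of infinity $N^\flat\subset\Int N$. For a short time, the homotopy $\alpha_\varepsilon$ moves $N^\flat$ within $N$, and it ends in a compact polyhedron $P\subset N$. The variation of $h$ along its tracks is bounded. After simplicial approximation in $P$, a cycle $z$ over $N^\flat$ is therefore homologous to a simplicial cycle in $P^+$ by a chain whose norm is at most a constant times $\|z\|$. The simplicial cycles of $P^+$ form a finite-dimensional space, and all of them bound in $N^+$. Choose a basis of this space in reduced echelon form and a filling of each basis element. Extending linearly gives fillings with a bounded ratio of norms. This provides $c'$.

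For the uniform estimate, lift the basis simplices near infinity to $\widetilde X$. A chain now has coordinates in $V_1$, and the maximum $|z|$ of their norms satisfies
\[
 \|z\|\leq|z|\leq e\|z\|.
\]
The boundary operator $\partial_L$ is obtained from $\partial$ by replacing each nonzero entry $\tau^i$ with a block $t^{-i}\rho_0(g)$. Let $\tilde s$ be obtained from $s$ by replacing $\tau$ with the scalar matrix $t^{-1}$, and put
\[
 \Xi=1+\partial_L\tilde s+\tilde s\partial_L .
\]
By Lemma \ref{Lemma: contraction}(b), these operators are defined on chains sufficiently near infinity. Moreover, any fixed composite of them takes chains sufficiently near infinity to chains over $N^\flat$.

If all the matrices $\rho_0(g)$ were replaced with $1$, the operator $\Xi$ would vanish, by Lemma \ref{Lemma: contraction}(a). Hence every block of $\Xi$ is a sum of terms $t^iJ$ with $|i|\leq2R$ and $J\in\mathfrak a$. By \eqref{Eq: nilpotence} and \eqref{Eq: kappa},
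\begin{equation}\label{Eq: decay}
 |\Xi^kz|\leq e^{2Rk-\kappa\lfloor k/d\rfloor}|z|
 \leq e^{2Rd-Rd\lfloor k/d\rfloor}|z| .
\end{equation}
Fix $k$ so large that this gives $c'\|\Xi^kz\|\leq\|z\|$. Let $z$ be a cycle so near infinity that the following formula is defined and all its terms lie over $N^\flat$. Since $\Xi z=z+\partial_L\tilde sz$ is again a cycle, induction gives
\[
 z=\partial_L\Bigl(\tilde s\sum_{i<k}\Xi^iz\Bigr)+\Xi^kz .
\]
By \eqref{Eq: decay}, the chain in parentheses has norm at most $e^{3Rd+1}\|z\|$. By the first paragraph, $\Xi^kz$ bounds a chain of norm at most $\|z\|$. Their sum is the required filling.
\end{proof}

\begin{proposition}\label{Prop: Arf bound}
Put $\mathcal H=H_m(X^+;L)$. Suppose that $H_{m-1}(N^+;L)=0$, that $H_m(U^+;L)\to\mathcal H$ is onto, and that $\lambda$ is nondegenerate on $\mathcal H$. Then the Arf invariant of $(\mathcal H,q)$ has a representative of absolute value at most $e^{6Rd+6}$.
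\end{proposition}

\begin{proof}
Let $\Lambda\subset\mathcal H$ consist of the classes represented by singular cycles of norm at most one. It is an $\mathcal O$-submodule which spans the finite-dimensional space $\mathcal H$. By Lemma \ref{Lemma: quadratic form}(a), both $q$ and $\lambda$ take values in $\mathcal O$ on $\Lambda$. Since $\lambda$ is nondegenerate, $\Lambda$ is a lattice. We claim that its dual lattice satisfies
\begin{equation}\label{Eq: almost unimodular}
 \Lambda^\#\subset t^{\,3Rd+3}\Lambda .
\end{equation}

Let $\xi\in\Lambda^\#$. The $m$-chains of norm at most one on the dual cell decomposition of $X^+$ form a free $\mathcal O$-module. The cycles among them form a direct summand, because the quotient embeds in a free module over a principal ideal domain. The functional $\lambda(\xi,\cdot)$ takes values in $\mathcal O$ on these cycles. Extend it to an $\mathcal O$-valued functional on the whole module, and then $K$-linearly to all dual $m$-chains. The result is a cocycle $\chi$ which represents $\lambda(\xi,\cdot)$ and satisfies $|\chi(z)|\leq e\|z\|$.

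For an $m$-simplex $\sigma$ of $X^+$ with barycenter $y$ and dual cell $\sigma^\vee$, define $\zeta_\sigma\in L_y$ by
\[
 \omega(\zeta_\sigma,v)=\chi(v\,T\sigma^\vee)\qquad(v\in L_{Ty}).
\]
Then $\zeta=\sum\zeta_\sigma\sigma$ is a locally finite cycle whose intersection number with each class $\eta\in\mathcal H$ is $\lambda(\xi,\eta)$. On both $\sigma$ and $\sigma^\vee$ the height differs by at most $1/2$ from its value at $y$. Hence \eqref{Eq: dual norms} gives $\|\zeta\|\leq e^2$.

Write $\zeta=\zeta_0+\zeta_\infty$, where $\zeta_0$ is finite and $\zeta_\infty$ is the part of $\zeta$ in a small neighborhood of infinity. Apply Lemma \ref{Lemma: filling} to the finite cycle $\partial\zeta_0=\partial\zeta_\infty$. It gives a chain $w$ in $N^+$ such that $\zeta_0+w$ is a finite cycle of norm at most $e^{3Rd+3}$. This cycle differs from $\zeta$ only over $N$, and every class in $\mathcal H$ is represented over $\Int U$. It therefore has the same intersection numbers as $\xi$, and so it represents $\xi$. This proves \eqref{Eq: almost unimodular}.

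An alternating form over a discrete valuation ring is an orthogonal sum of planes. Choose a corresponding basis $\xi_i,\eta_i$ of $\Lambda$. The vector $\xi_i/\lambda(\xi_i,\eta_i)$ lies in $\Lambda^\#$, so \eqref{Eq: almost unimodular} gives $|\lambda(\xi_i,\eta_i)|\geq e^{-3Rd-3}$. Every term in \eqref{Eq: Arf} now has absolute value at most $e^{6Rd+6}$, and so does their sum.
\end{proof}

\section{The Arf invariants of the examples}

Return to the manifolds of Section~2. For $r\geq0$, form the two-ended open manifold
\[
 N_r\cup_{Y_r}U_r\cup_{Y_r'}N_r' .
\]
Its fundamental group is $\Gamma_r$. Let $X_r$ be the finite cover corresponding to $\Gamma_r^0$, with the $(Q_r*D)$-marking \eqref{Eq: markings}. Write $X_r=U\cup N$, where $U$ covers $U_r$ and $N$ covers $N_r\sqcup N_r'$. Then $N$ is also a neighborhood of infinity in $X_0$, and the two $D$-markings agree on it. The manifold $X_0$ is homotopy equivalent to a finite cover of the double of $N_0$, so it is sparse by Proposition \ref{Prop: model}(c).

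\begin{proposition}\label{Prop: computation}
For $r\geq1$, the decomposition $X_r=U\cup N$ satisfies the three hypotheses of Proposition \ref{Prop: Arf bound}, with $Q=Q_r$. The Arf invariant is represented by an element
\begin{equation}\label{Eq: leading term}
 (u+u^{-1})\,t^{3\ell_r}+\delta_r
\end{equation}
such that $|\delta_r|\leq e^{\ell_r}$ for every value of $\kappa$.
\end{proposition}

\begin{proof}
By Propositions \ref{Prop: model}(c) and \ref{Prop: twin}, the homology of $N$ and of $\partial U$ vanishes in degrees $m-1$ and $m$, with any local coefficients. The Mayer--Vietoris sequence gives $H_m(U;E)\cong\mathcal H$. Since $U_r$ is homotopy equivalent to a wedge of $Y_r$ and its basis spheres, $\mathcal H$ is the direct sum of one copy of $E$ for each lift of a basis sphere to $U$.

Consider a summand $\pm\langle p,p'\rangle$ of $\Theta_r$. Both $p$ and $p'$ lie in the normal subgroup $\Gamma^0$. The two spheres of this summand therefore lift to $60$ pairs of spheres, with forms
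\[
 \pm\langle\gamma p\gamma^{-1},\gamma p'\gamma^{-1}\rangle,
\]
where $\gamma$ runs over a transversal of $\Gamma^0$. Distinct pairs are orthogonal.

Fix one such pair $S,S'$, and let $J,J'$ be the involutions of $E$ given by its two self-intersection elements. Let $v$ run over the standard basis of $V_1\oplus V_2$, and let $v^*$ be the $\omega$-dual basis vector. By \eqref{Eq: lambda on spheres}, the classes $S\otimes v$ and $S'\otimes v^*$ form a symplectic basis for the part of $\mathcal H$ which they span. In particular, $\lambda$ is nondegenerate on $\mathcal H$. By Lemma \ref{Lemma: quadratic form}(b), this pair contributes
\[
 \sum_v\omega(v,Jv)\,\omega(v^*,J'v^*)
 =\sum_{v,w}\omega(v,Jw)\,\omega(w^*,J'v^*)
 =\tr(JJ')
\]
to the Arf invariant. The first equality holds because both factors are symmetric in $v$ and $w$, so the off-diagonal terms cancel in pairs.

Traces are invariant under conjugation. By \eqref{Eq: conjugates} and \eqref{Eq: theta}, the Arf invariant is thus represented by
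\begin{equation}\label{Eq: trace sum}
 \sum_{j=1}^r\ \sum_{c\in A_5}
 \Bigl(\tr\rho\psi_c\bigl((\ba\bb)^{-\ell_j}\bigr)
 +\tr\rho\psi_c\bigl(\ba k_j^{-1}\ba\,(\ba\bb)^{-\ell_j}k_j\bigr)\Bigr).
\end{equation}
By Lemma \ref{Lemma: group}, the two elements occurring in the $(j,c)$ term project to $\tau^{-3\ell_j}$ in $D$ if $c=1$, and to $\tau^{-\ell_j}$ otherwise. By \eqref{Eq: trace bound} and \eqref{Eq: lengths}, every term other than $(j,c)=(r,1)$ has absolute value at most $e^{\ell_r}$.

In the remaining term, the first trace is $d(t^{3\ell_r}+t^{-3\ell_r})=0$, since $d=|Q_r|$ is even. Let $k\ne1$ be the image of $k_r$ in $Q_r$. By \eqref{Eq: representation}, the element $ak^{-1}a\,\tau^{-3\ell_r}k$ acts on $V_1$ as
\[
 t^{-3\ell_r}\,\beta k^{-1}\beta^{-1}k .
\]
The matrix $\beta k^{-1}\beta^{-1}k$ is diagonal with entries $\beta_g/\beta_{kg}$. One entry is $u$, one is $u^{-1}$, and the other $d-2$ are equal to $1$. The action on $V_2$ is by the inverse matrix. Hence the second trace is
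\[
 (u+u^{-1})(t^{3\ell_r}+t^{-3\ell_r}),
\]
and \eqref{Eq: trace sum} has the form \eqref{Eq: leading term}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th: main}]
Propositions \ref{Prop: model} and \ref{Prop: twin} give (b), the contractibility of both manifolds, and the equivalence in (a). Polyhedra of the same infinite simple homotopy type have homeomorphic products with $I^\infty$ by West's theorem \cite{Wes71}; see also \cite{CS76}.

Suppose that $M'$ has a $\cZ$-compactification. Being an ANR and being a $\cZ$-set are local properties. Adding the $\cZ$-boundaries of $M$ and $M'$ to the two ends therefore gives a $\cZ$-compactification of $N_0\cup U_0\cup N_0'$. Its finite cover corresponding to $\Gamma^0_0$ is a $\cZ$-compactification of $X_0$. Let $R$ be the constant of Lemma \ref{Lemma: contraction} for this compactification.

Choose $r>12R$, and put $d=|Q_r|$ and $\kappa=3Rd$. By \eqref{Eq: lengths}, we have $\ell_r>12Rd$. Since $|u+u^{-1}|=e^{-2\kappa}$, the first term of \eqref{Eq: leading term} has absolute value
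\[
 e^{\,3\ell_r-6Rd}>e^{2\ell_r}.
\]
This exceeds $|\delta_r|$, so it is the absolute value of the whole expression \eqref{Eq: leading term}. The exponent is positive and odd.

For $c\in K$, either $|c^2+c|\leq1$, or $|c^2+c|=|c|^2$ is an even power of $e$. Adding $c^2+c$ to \eqref{Eq: leading term} therefore cannot decrease its absolute value. Hence every representative of the Arf invariant of $X_r$ has absolute value greater than $e^{2\ell_r}>e^{24Rd}$. Proposition \ref{Prop: Arf bound} gives a representative of absolute value at most $e^{6Rd+6}\leq e^{12Rd}$. This contradiction proves (c).
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor: no characterization}]
The manifolds $M$ and $M'$ are contractible, so their tangent bundles are trivial and correspond under the simple equivalence $f$. A property of the stated kind holds for both or for neither, whereas exactly one of them is $\cZ$-compactifiable.
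\end{proof}

\begin{remark}[Scope of the obstruction]\label{Rem: scope}
Since $M'\times I^\infty\cong M\times I^\infty$, the manifold $M'$ satisfies the Chapman--Siebenmann conditions. Hence $M'\times[0,1]$ is $\cZ$-compactifiable by \cite{GG20}. This does not conflict with our argument, which uses Poincar\'e duality without boundary both in Lemma \ref{Lemma: contraction} and in Proposition \ref{Prop: Arf bound}.

The congruence on $n$ is needed for the forms $\langle p,p'\rangle$ to exist in the orientable case, and the inequality $n\geq10$ provides the range of degrees used in Lemma \ref{Lemma: contraction}. We have not decided whether such pairs of contractible manifolds exist in the other dimensions.
\end{remark}

\end{document}
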